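\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\pd}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Rc}{\operatorname{Rc}}
\newcommand{\Sc}{\operatorname{Sc}}
\newcommand{\can}{g_{\mathrm{can}}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The Ricci flow neckpinch beyond all orders}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\setlength{\parskip}{1ex plus 1ex}

\section{Introduction}

\subsection{Antecedents}

A neckpinch is the simplest way for Ricci flow to become singular on only part
of a manifold, but it is hard to describe accurately. The shrinking cylinder has
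a neutral mode, so a typical neck approaches it only at a logarithmic rate. An
expansion in the logarithm, carried to any fixed order, leaves an error larger
than every power of the radius.

Angenent and Knopf constructed Type I neckpinches $ds^2+\psi^2\can$ on $S^{n+1}$
in \cite{AK1}. In \cite[Theorem 1]{AK2} they found the leading behavior for an
open subset of the metrics with both rotational and reflection symmetry. These
solutions become singular only on the central orbit $s=0$. In the variables
\begin{equation}\label{eq:variables}
u=\frac{\psi}{\sqrt{2(n-1)(T-t)}},\qquad \sigma=\frac{s}{\sqrt{T-t}},\qquad
\tau=-\log(T-t),
\end{equation}
they satisfy
\begin{equation}\label{eq:AK}
u=1+\frac{\sigma^2-2}{8\tau}+o\Bigl(\frac1\tau\Bigr),\qquad
u\sim\sqrt{1+\frac{\sigma^2}{4\tau}},\qquad
\psi\sim\frac{\sqrt{n-1}}2\frac{s}{\sqrt{\log(1/s)}}
\end{equation}
in the inner region $\sigma=O(1)$, the intermediate region
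$\sigma=O(\sqrt\tau)$, and the outer region, respectively.

Mahmoudian \cite{Ma} showed that a Type I neckpinch with the same symmetries
either obeys the first formula or converges exponentially. Degenerate neckpinches
were constructed in \cite{AIK}, and neckpinches with less symmetry in \cite{IKS}.
Without symmetry, Fang and Li \cite{FL} proved strong uniqueness of cylindrical
tangent flows. Bamler and Lai \cite{BL} obtained asymptotics of ancient
cylindrical flows to every order in $1/|\tau|$, on regions of size
$\sqrt{\log|\tau|}$. For stability of nondegenerate neckpinches of mean curvature
flow, see \cite{SX,Sz,CDS}. Errors of power size are known for the semilinear
heat equation \cite{FZ,NZ}, where the profile used for comparison is another,
non-explicit, solution.

In this paper we replace the three formulas \eqref{eq:AK} by one explicit series.
It is valid in a full space-time neighborhood of the singularity, it needs no
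symmetry, and when cut off at the right place it is accurate to a power of the
radius.

\subsection{Overview}

Let $(M^{n+1},g(t))$, $0\le t<T$, be a Ricci flow on a closed manifold, with
$n\ge2$. A point is the center of a \emph{$\delta$-neck of radius $r$} if it has
a neighborhood on which $r^{-2}g$ is $\delta$-close in
$C^{\lfloor1/\delta\rfloor}$ to the unit cylinder
$(-1/\delta,1/\delta)\times S^n$, with the point on the middle sphere. We work in
an open set $\cU\subseteq M$ with the following property.
\begin{itemize}
\item[(NP)] The curvature is bounded near $\pd\cU$. For each $\delta>0$ there is
$K$ such that every point of $\cU\times[0,T)$ with $|\Rm|\ge K$ is the center of
a $\delta$-neck.
\end{itemize}
Where the curvature is large, $\cU$ carries Hamilton's foliation by spheres of
constant mean curvature \cite{H}. We let each leaf move with mean normal velocity
zero, and label the moving leaves by $x$. Define $\psi(x,t)$ so that the leaf has
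area $|S^n|\psi^n$, and let $ds/dx$ be the mean of $|\nabla x|^{-1}$ over the
leaf. On a warped product these are the usual $\psi$ and $ds$.

A \emph{neckpinch} is a moving leaf $x_0$ with $\psi(x_0,t)\to0$ as
$t\nearrow T$. We measure $s$ from it and use the variables \eqref{eq:variables}.
The neckpinch is \emph{degenerate} if $u(0,\tau)-1=O(e^{-\beta\tau})$ for some
$\beta>0$, and \emph{nondegenerate} otherwise.

\medskip
\noindent\textbf{A uniform expansion. }Put
\[
\ell=\log\frac1{\psi^2},\qquad w=\frac{2(n-1)(T-t)}{\psi^2}=\frac1{u^2}.
\]
The inner, intermediate and outer regions correspond to $w\approx1$, $0<w<1$ and
$w\approx0$. The expansion parameter is a solution $a(\ell)\searrow0$ of
\begin{equation}\label{eq:a}
\frac{da}{d\ell}=-a^2+\mu a^3,\qquad \mu=\frac{5-n}2 .
\end{equation}
Such solutions are translates of one another, and $1/a=\ell-\mu\log\ell+O(1)$.

\begin{theorem}\label{Main}
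There are polynomials $p_k(w)$ of degree at most $k$ and a number $\kappa>0$,
depending only on $n$, with the following property. For every nondegenerate
neckpinch there is exactly one solution $a(\ell)\searrow0$ of \eqref{eq:a} such
that
\begin{equation}\label{eq:main}
\Bigl|\,\psi_s^2-\frac{n-1}2\sum_{1\le k\le1/a}p_k(w)\,a^k\Bigr|\le C\psi^{\kappa}
\end{equation}
on an interval of leaves around $x_0$, for all $t$ close to $T$. No other leaf of
this interval pinches, and its length stays bounded. Its curvature tensor is that
of $ds^2+\psi^2\can$ up to $O(\psi^{\kappa-2})$.

\textbf{Rotational symmetry:} if the leaves are orbits of an isometric action of
$\mathrm{SO}(n+1)$, one may take any $\kappa<1$.

\textbf{Reflection symmetry:} if moreover $\psi$ is even in $s$, one may take any
$\kappa<2$.
\end{theorem}

The $p_k$ are given by a recursion with rational coefficients, starting from
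\[
p_1=1-w,\qquad p_2=\frac12+\frac{4-n}2(1-w)^2 .
\]
The term $k=1$ is the behavior \eqref{eq:AK}. At $t=T$ one has $w=0$, and
\eqref{eq:main} determines the final cusp up to a relative error of power size.
For example, integrating its first term gives, with $\Lambda=\log(1/s)$,
\[
\psi(s,T)=\frac{\sqrt{n-1}}2\frac s{\sqrt\Lambda}
\Bigl\{1-\frac{n-3}8\,\frac{\log\Lambda}\Lambda+O\Bigl(\frac1\Lambda\Bigr)\Bigr\}.
\]

\medskip
\noindent\textbf{Divergence. }In dimensions three, four and five, the sum in
\eqref{eq:main} cannot be continued to infinity.

\begin{theorem}\label{Series}
For every $n\ge2$ and $R>1$,
\[
\limsup_{k\to\infty}\Bigl(\frac1{k!}\max_{|w|\le R}|p_k(w)|\Bigr)^{1/k}\le R .
\]
If $n\in\{2,3,4\}$, equality holds, and $\sum_kp_k(w)a^k$ has radius of
convergence zero for almost every real $w$.
\end{theorem}

\medskip
\noindent\textbf{Stability and sharpness. }The expansion holds for an open set in
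the space of all metrics, and the exponents $1$ and $2$ are optimal.

\begin{theorem}\label{Open}
Let $g(t)$ be one of the solutions of \cite[Theorem 1]{AK2}, started from a time
at which it is smooth.
\begin{enumerate}
\item Every metric on $S^{n+1}$ sufficiently $C^\infty$-close to $g(0)$ develops a
nondegenerate neckpinch. The curvature stays bounded outside any interval of
leaves around it, and the diameter stays bounded.
\item For $m=3$ and $m=4$ there is a rotationally symmetric nondegenerate
neckpinch with the same $T$ and $a$ as $g$, reflection symmetric if $m=4$, with
the following property. Compared at equal $t$ and $\psi$, the values of
$\psi_s^2$ for the two solutions differ somewhere in the inner region by
$\psi^{m-2+o(1)}$ as $t\nearrow T$.
\end{enumerate}
\end{theorem}

Three things are not proved here: divergence for $n\ge5$, the best $\kappa$
without symmetry, and the deduction of (NP) from an assumption on the tangent
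flow alone.

Section \ref{sec:series} constructs and estimates the series.
Section \ref{sec:reduction} removes the symmetry assumptions by means of the neck
improvement theorem of Brendle \cite{Br} and Brendle--Naff \cite{BN}.
Section \ref{sec:asymptotics} proves Theorem \ref{Main}, and
Section \ref{sec:stability} proves Theorem \ref{Open}. The comparison of spectral
modes follows \cite{FK,MZ2}. Cancelling the neutral mode of a difference by a
change of scale is an idea of \cite{FZ}. The shooting argument is of the kind
used in \cite{BK,MZ1}, and pseudolocality serves to extend necks as in \cite{BL}.

\section{The universal series}\label{sec:series}

\subsection{The radius as a coordinate}
For a warped product, Ricci flow is the system
\begin{equation}\label{eq:flow}
\psi_t=\psi_{ss}-(n-1)\frac{1-\psi_s^2}\psi,\qquad (ds)_t=n\frac{\psi_{ss}}\psi\,ds .
\end{equation}
Where $\psi_s\ne0$, write $\psi_s^2=V(r,t)$ with $r=\psi$. As in \cite{ACK}, one
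has $\cF[V]=0$, where
\[
\cF[V]=V_t-VV_{rr}+\tfrac12V_r^2-\frac{n-1-V}rV_r-\frac{2(n-1)}{r^2}V(1-V).
\]
Set
\[
\nu=\frac{n-1}2,\qquad V=\nu y(\ell,w),\qquad \theta=w\pd_w,\qquad D=\pd_\ell+\theta .
\]
Then $r\pd_r=-2D$ and $\pd_t=-4\nu r^{-2}\pd_w$. Hence $r^2\cF[V]=4\nu^2\cE[y]$,
where
\begin{gather*}
\cE[y]=y_\ell+Ly-Q(y,y),\qquad L=(w-1)\pd_w-1,\\
Q(y,\tilde y)=yD^2\tilde y+yD\tilde y-\tfrac12Dy\,D\tilde y-\nu y\tilde y .
\end{gather*}
The advantage of these variables is that $L$ and $Q$ preserve polynomials in $w$.

\subsection{The coefficients}
Substitute $y=\sum_{k\ge1}p_k(w)a^k$. Let $Q^d_{ij}$, $0\le d\le4$, be the
coefficient of $a^{i+j+d}$ in $Q(a^ip_i,a^jp_j)$. Then $\cE[y]=0$ becomes
\begin{equation}\label{eq:recursion}
Lp_k=(k-1)p_{k-1}-\mu(k-2)p_{k-2}+\sum_{i+j+d=k}Q^d_{ij}.
\end{equation}
With $z=1-w$ one has $Lz^j=(j-1)z^j$. So $Lp=f$ has a polynomial solution exactly
when $f'(1)=0$, and it is unique up to a multiple of $z$.

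Take $p_1=z$. Then $Q^0_{11}=\frac{4-n}2z^2-z-\frac12$, and
$p_2=\frac12+\frac{4-n}2z^2$ solves the second equation. The third reads
\begin{equation}\label{eq:p3}
Lp_3=\tfrac12(7-n)(4-n)z^3-2(5-n)z^2+\bigl(\tfrac{5-n}2-\mu\bigr)z ,
\end{equation}
which explains the value of $\mu$. For $k\ge3$, adding $\alpha z$ to $p_k$ changes
the coefficient of $z$ on the right of equation $k+1$ by $(k-2)\alpha$. Exactly
one $\alpha$ therefore makes that equation solvable. This defines all the $p_k$,
and $\deg p_k\le k$ by induction.

\subsection{An upper bound for the coefficients}

\begin{lemma}\label{lem:Gevrey}
If $1<R<\rho$, then $\max_{|w|\le R}|p_k|\le C\rho^kk!$.
\end{lemma}

\begin{proof}
For $p=\sum\pi_jw^j$, let $|p|_m=\sum(1+j)^m|\pi_j|R^j$. These norms are
submultiplicative. Since $R>1$, each derivative of $p$ at $w=1$ is bounded by
$C|p|_0$. Put
\[
[p]=|p''|_0+|p(1)|,\qquad N_k=[p_k]+|p_k'(1)| .
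\]
Then $N_k$ is comparable to $|p_k|_2$, and $N_1=1$.

If $Lp=f$, then $p(1)=-f(1)$ and $p''=Mf''$, where $Mf=(w-1)^{-1}\int_1^wf$. One
has $|Mw^j|_0=m_jR^j$ with $m_j\le\min\{1,C/(j+1)\}$. So $[p]$ is the seminorm
$|Mf''|_0+|f(1)|$ of $f$, and this seminorm is at most $C|f|_1$.

The largest terms in \eqref{eq:recursion} are $f=(k-1)p+(1-w)h$, where
$p=p_{k-1}$ and $h=\theta^2p$. We compute
\[
Mf''=(k-1)Mp''-h'-Mh',\qquad |h'-w^2p'''|_0+|Mh'|_0\le CN_{k-1}.
\]
For $j\le k$ one has $(k-1)m_j+Rj\le Rk+C$. Indeed, use $m_j\le1$ if
$j\le(1-1/R)k$, and $km_j\le C$ otherwise. Applying this to each monomial of
$p''$ shows that $f$ contributes at most $Rk[p_{k-1}]+CN_{k-1}$ to $[p_k]$.

For the other terms, recall that $\deg p_j\le j$, and that each $\pd_\ell$ costs a
factor $Ck$ and raises the order in $a$. For $i+j+d\le k+1$ this gives
\begin{gather*}
|Q^0_{ij}-p_i\theta^2p_j|_1+|(Q^0_{ij})'(1)|\le CN_iN_j,\qquad
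|p_i\theta^2p_j|_1\le CjN_iN_j,\\
|Q^d_{ij}|_1\le Ck^dN_iN_j\quad(d\ge1).
\end{gather*}
Let $S_m=\sum_{i+j=m}N_iN_j$, and let $S_m'$ be the same sum restricted to
$i,j\ge2$. Equation $k$ and the solvability condition for equation $k+1$ give, for
$k\ge3$,
\begin{align*}
[p_k]&\le Rk[p_{k-1}]+C\Bigl(N_{k-1}+kS_k'+\sum_{d=1}^4k^dS_{k-d}\Bigr),\\
(k-2)|p_k'(1)|&\le C\Bigl([p_k]+S'_{k+1}+\sum_{d=1}^4k^dS_{k+1-d}\Bigr).
\end{align*}
Since $S_k\le2N_{k-1}+S_k'$, we obtain
\begin{equation}\label{eq:Nk}
N_k\le(Rk+C)N_{k-1}+C\Bigl(kS_k'+\frac{S_{k+1}'}k+\sum_{d=1}^4k^dS_{k-d}\Bigr).
\end{equation}

Suppose $N_j\le B^{j-1}j!$ for $j<k$. Because $\sum_{i+j=m}i!j!\le C(m-1)!$,
\eqref{eq:Nk} gives $N_k\le C(B^{-1}+k^{-1})B^{k-1}k!$. Taking $B$ large, we
conclude by induction that $\rho_*=\limsup(N_k/k!)^{1/k}$ is finite.

Suppose $\rho_*>R$, and choose $R<\rho_1<\rho_*<\rho_2<2\rho_1$. Let
$G_k=\max_{j<k}N_j/(\rho_1^jj!)$. For $2\le i\le m/2$ one has
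$\binom mi^{-1}\le(i/m)^i\le4i^2m^{-2}2^{-i}$. Using $N_i\le C\rho_2^ii!$ for the
smaller index, we find for $m\le k+1$ that
\[
S_m'\le CG_k\rho_1^m\frac{m!}{m^2}\sum_ii^2\Bigl(\frac{\rho_2}{2\rho_1}\Bigr)^i
\le CG_k\rho_1^m(m-2)! .
\]
Hence $S_m\le CG_k\rho_1^m(m-1)!$ for $m\le k$. Now \eqref{eq:Nk} yields
$N_k\le(R/\rho_1+C/k)G_k\rho_1^kk!$. So $G_k$ is eventually constant, which
contradicts $\rho_1<\rho_*$.
\end{proof}

\subsection{Divergence}

\begin{proof}[Proof of Theorem \ref{Series}]
The upper bound is Lemma \ref{lem:Gevrey}. Let $c_k$ be the coefficient of
$(-w)^k$ in $p_k$. Then $c_1=1$, and the terms of top degree in
\eqref{eq:recursion} give
\[
(k-1)c_k=\sum_{i+j=k}\Bigl(\frac{i^2+j^2-ij+i+j}2-\nu\Bigr)c_ic_j .
\]
For $n=2,3$, all terms are positive and $c_2\ge\frac12$. Keeping only those with
$i=1$ or $j=1$, we get
\[
(k-1)c_k\ge\bigl((k-1)^2+2-2\nu\bigr)c_{k-1}\ge(k-1)^2c_{k-1}\qquad(k\ge3).
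\]
Thus $c_k\ge\frac12(k-1)!$.

For $n=4$, one has $c_k=0$ for all $k\ge2$. Let $d_k$ be the coefficient of
$(-w)^{k-1}$ in $p_k$. By \eqref{eq:p3}, $d_3=-2$. For $k\ge4$, only $Q^0_{1,k-1}$
and $Q^0_{k-1,1}$ reach degree $k-1$ on the right of \eqref{eq:recursion}. They
give $(k-2)d_k=\bigl((k-2)^2-1\bigr)d_{k-1}$, so that $d_k=-(k-1)(k-3)!$.

In all three cases, Cauchy's estimate gives the asserted equality. If the radius
of convergence were positive on a set of positive measure, then $|p_k|\le C^k$
would hold on a bounded set of positive measure. Since $\deg p_k\le k$, the Remez
inequality would bound the coefficients of $p_k$ by $C_1^k$, which is false.
\end{proof}

\textsc{Remark. }The series $\sum c_k(-aw)^k$ solves the steady equation. It is
the expansion of the Bryant soliton at infinity.

\subsection{Optimal truncation}
Fix a smooth function $\chi$ equal to $1$ on $(-\infty,0]$ and to $0$ on
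$[1,\infty)$, and define
\[
Y(\ell,w)=\sum_{k\ge1}\chi(k-1/a)\,p_k(w)a^k .
\]

\begin{lemma}\label{lem:Y}
For each $\gamma<1$ there is $R>1$ such that the following hold on $|w|\le R$ as
$\ell\to\infty$. The residual $\cE[Y]$, each of its derivatives, and the
difference between $Y$ and the sum in \eqref{eq:main} are $O(e^{-\gamma\ell})$.
Moreover,
\[
\pd_\ell^i\pd_w^j(Y-p_1a-p_2a^2)=O(a^{3+i})\qquad\text{for all }i,j\ge0 .
\]
\end{lemma}

\begin{proof}
Let $K=\lfloor1/a\rfloor=(1+o(1))\ell$. Apply Lemma \ref{lem:Gevrey} with $\rho$
close to $1$, and use Cauchy's estimates for derivatives in $w$. The terms of
$\cE[Y]$ of order at most $K$ in $a$ cancel. There remain $O(K^2)$ terms. Each is
bounded, with any fixed number of derivatives, by $CK^C\rho^{2K}i!j!a^{i+j}$, where
$0\le i,j\le K+1$ and $i+j\ge K-3$. The sequence $k!a^k$ is nonincreasing for
$k\le K$, and at most doubles at the next step. Lowering $i$ or $j$ until
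$i+j=K-3$, we get
\[
i!j!a^{i+j}\le4(K-3)!\,a^{K-3}\le CK^Ce^{-K}.
\]
This proves the exponential bounds if $\rho^2<e^{1-\gamma}$. The last assertion
follows by summing $k!a^k\le C\sqrt k\,(ka/e)^k$ over $3\le k\le K+1$, since
$\rho<e$.
\end{proof}

\section{Reduction to a warped product}\label{sec:reduction}

\subsection{Two facts about necks}
The first fact is standard.

\begin{lemma}\label{lem:forward}
Given $\delta,\eps\in(0,1)$, there is $\delta'>0$ with the following property. Let
$(p,t_*)$ be the center of a $\delta'$-neck of radius $r$ in a closed Ricci flow.
As long as the flow exists and $0\le4\nu(t-t_*)\le(1-\eps)r^2$, the point $(p,t)$
is the center of a $\delta$-neck whose squared radius is within $\delta r^2$ of
$r^2-4\nu(t-t_*)$.
\end{lemma}

\begin{proof}
Take a sequence with $\delta'\to0$ and $r=1$. Pseudolocality
\cite[Theorem 10.3]{P} bounds the curvature for a definite time. By Shi's
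estimates, a subsequence converges on this time interval to a complete flow of
bounded curvature that starts from the cylinder. It is the shrinking cylinder by
\cite{CZ}. Finitely many repetitions, their number depending on $\eps$, cover the
stated interval.
\end{proof}

The second fact concerns \emph{evolving} necks, which are close to the shrinking
cylinder on a long backward time interval. Rescale such a neck to unit radius. Its
center is \emph{$\eps$-symmetric} if, on a backward parabolic neighborhood of a
fixed size, there are time-independent vector fields $X_1,\dots,X_{n(n+1)/2}$ such
that
\begin{itemize}
\item the tensors $\cL_{X_i}g$ have size at most $\eps$ in $C^2$;
\item the components of the $X_i$ normal to the leaves have size at most $\eps$;
\item on each leaf the $X_i$ are orthonormal up to $\eps$, for the $L^2$ product
divided by $(\text{area})^{(n+2)/n}$.
\end{itemize}
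The \emph{neck improvement theorem} (\cite[Theorem 8.6]{Br} for $n=2$,
\cite[Theorem 4.8]{BN} for $n\ge3$) provides constants $L_1$ and $\eps_1$ with this
property. If $(p,t)$ is the center of an evolving $\eps_1$-neck of unit radius,
and all points of $B_{g(t)}(p,L_1)\times[t-L_1,t)$ are $\eps$-symmetric with
$\eps\le\eps_1$, then $(p,t)$ is $\eps/2$-symmetric.

\subsection{The equation for the radius}

\begin{lemma}\label{lem:reduction}
There are $\delta_0,\gamma_0>0$, depending only on $n$, with the following
property. Suppose $|\Rm|<K$ at $t=0$ and near $\pd\cU$, and that every point of
$\cU\times[0,t_1]$ with $|\Rm|\ge K$ is the center of a $\delta_0$-neck. Then on
the leaves in $\cU$ with $\psi\le r_0$ and $t\le t_1$, one has
\begin{equation}\label{eq:approx}
\psi_t=\psi_{ss}-(n-1)\frac{1-\psi_s^2}\psi+\frac{E_1}\psi,\qquad
(ds)_t=\Bigl(n\frac{\psi_{ss}}\psi+\frac{E_2}{\psi^2}\Bigr)ds,
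\end{equation}
with $|\psi^j\pd_s^jE_i|\le C_j\psi^{2\gamma_0}$ and
$|\pd_s^j\psi|\le C_j\psi^{1-j}$ for all $j$. The curvature tensor differs from
that of $ds^2+\psi^2\can$ by at most $C_0\psi^{2\gamma_0-2}$. The constants $r_0>0$
and $C_j$ depend only on $n$ and $K$.
\end{lemma}

\begin{proof}
On $\delta_0$-necks, the scalar curvature satisfies
$|\nabla\Sc|\le C\delta_0\Sc^{3/2}$ and $0<\pd_t\Sc\le C\Sc^2$. So if
$\Sc(p,t)\gg K$, the curvature is comparable to $\Sc(p,t)$ on a large backward
parabolic neighborhood. This neighborhood cannot reach $\pd\cU$ or $t=0$. Shi's
estimates bound all derivatives of the curvature there. A limit of such
neighborhoods as $\delta_0\to0$ and $\Sc/K\to\infty$ has cylindrical time slices,
so it is the shrinking cylinder.

We may therefore fix $\delta_0$, $K'$ and $\Lambda=\Lambda(n)>1$ so that each point
with $\Sc\ge K'$ is the center of an evolving $\eps_1$-neck, is $\eps_1$-symmetric,
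and has $\Sc\ge\Sc(p,t)/\Lambda$ on the neighborhood in the neck improvement
theorem. By induction, points with $\Sc\ge\Lambda^jK'$ are
$2^{-j}\eps_1$-symmetric. Thus each point is $\eps$-symmetric with
$\eps\le C\psi^{8\gamma_0}$, for some $\gamma_0(n)>0$.

Rescale so that $\psi=1$ at the point considered, and normalize the label $x$ to
agree with $s$ at the time considered. The foliation is obtained from the implicit
function theorem, so all space-time derivatives of $x$ are bounded. Let $X$ be a
combination of the $X_i$ with bounded coefficients. Since
$\nabla^2X=\Rm*X+\nabla\cL_Xg$, it is bounded in $C^3$. The function $Xx$ is
$O(\eps)$, so by interpolation it is $O(\eps^{1/3})$ in $C^2$ of space-time. Hence
\begin{equation}\label{eq:Lie}
\cL_XS=O(\eps^{1/3})\qquad\text{for }S=dx,\ \nabla^2x,\ x_t,\ \Rm .
\end{equation}

By compactness, if $\delta_0$ and $\eps$ are small, the $X_i$ are $C^1$-close to a
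basis of the rotation fields of the cylinder. At any point $q$ of a leaf $\Sigma$
we can therefore prescribe the tangential part of $X(q)$ and the skew tangential
part of $\nabla X(q)$. Let $e$ be the unit normal of $\Sigma$. Prescribing $X(q)$
in \eqref{eq:Lie} shows that $|\nabla x|$, $x_t$, $\Sc$ and $\Rc(e,e)$ are constant
on $\Sigma$ up to $O(\eps^{1/3})$. The normal velocity $-x_t/|\nabla x|$ has mean
zero, so $x_t=O(\eps^{1/3})$.

Now let the tangential part of $X(q)$ vanish. Then $X(q)=O(\eps)$. The endomorphism
$\nabla X(q)$ is skew and annihilates $e$, up to $O(\eps^{1/3})$, so it is that
close to a prescribed element of $\mathfrak{so}(T_q\Sigma)$. By \eqref{eq:Lie},
$\nabla^2x$ and $\Rm$ are within $O(\eps^{1/3})$ of $\mathrm{SO}(n)$-invariant
tensors. Up to this error, $\Sigma$ is umbilic, and $\Rm$ is determined by the
sectional curvatures $K_0$ of planes containing $e$ and $K_1$ of planes tangent to
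$\Sigma$. By interpolation, all these errors are $O(\eps^{1/4})$ together with any
number of derivatives.

Write $\approx$ for equality up to $O(\eps^{1/4})$, and let $H$ be the mean
curvature of $\Sigma$. The first variation of area gives $n\psi_s/\psi=H$. The
Riccati equation gives $H_s\approx-H^2/n-nK_0$, so $K_0\approx-\psi_{ss}/\psi$. By
the Gauss equation, the sphere $\Sigma$ has curvature $\approx K_1+H^2/n^2$. Volume
comparison and Klingenberg's injectivity radius bound then give
$K_1\approx(1-\psi_s^2)/\psi^2$. Finally, Ricci flow gives
\[
\psi_t/\psi\approx-K_0-(n-1)K_1,\qquad (ds)_t\approx-nK_0\,ds .
\]
This is \eqref{eq:approx}. One more interpolation bounds the derivatives of $E_1$
and $E_2$, after a slight decrease of $\gamma_0$.
\end{proof}

Under (NP), it follows that as $\psi\to0$,
\begin{equation}\label{eq:cylindrical}
\psi_s=o(1),\qquad \psi\psi_{ss}=o(1),\qquad (\psi^2)_t=-4\nu+o(1).
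\end{equation}
In the rotationally symmetric case, $E_1=E_2=0$.

\section{Asymptotics of the neckpinch}\label{sec:asymptotics}

\subsection{Profiles}
With $\tau$-derivatives taken at fixed $\sigma$, the system \eqref{eq:approx}
becomes
\begin{equation}\label{eq:u}
u_\tau=A(u-1)+\cN(u)+E,
\end{equation}
where $E$ collects the contributions of $E_1$ and $E_2$, and
\[
A=\pd_\sigma^2-\frac\sigma2\pd_\sigma+1,\qquad
\cN(u)=-\frac{(u-1)^2}{2u}+(n-1)\frac{u_\sigma^2}u
-nu_\sigma\int_0^\sigma\frac{u_{\sigma\sigma}}u .
\]
Let $(\cdot,\cdot)$ and $\|\cdot\|$ refer to $L^2(\R,e^{-\sigma^2/4}d\sigma)$, and
put $\|f\|_k=\|(2-A)^{k/2}f\|$. The monic Hermite polynomials satisfy
$Ah_m=(1-m/2)h_m$; in particular $h_1=\sigma$ and $h_2=\sigma^2-2$. We use the
standard inequalities
\begin{equation}\label{eq:Gauss}
\begin{gathered}
\|\sigma f\|_k+\|f_\sigma\|_k\le C\|f\|_{k+1},\qquad
|f(\sigma)|\le Ce^{\sigma^2/8}\|f\|_1,\\
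\Bigl\|(1+|\sigma|)^k\int_0^\sigma|f|\Bigr\|\le C\bigl\|(1+|\sigma|)^kf\bigr\| .
\end{gathered}
\end{equation}

A \emph{$\delta$-profile of rate $\gamma$} is a solution of \eqref{eq:u} on all of
$\R$ such that
\[
u\ge\tfrac12,\qquad |u(0,\tau)-1|+|u_\sigma|+|u_{\sigma\sigma}|\le\delta,\qquad
\|E\|\le Ce^{-\gamma\tau},
\]
and each higher $\sigma$-derivative is bounded. We call it simply a \emph{profile}
if it exists for all large $\tau$, and one may let $\delta\to0$ as $\tau\to\infty$.
All norms $\|u\|_k$ of a $\delta$-profile are bounded. By interpolation, the
difference $\varphi$ of two of them satisfies
\begin{equation}\label{eq:interp}
\|\varphi\|_k\le C_{k,\eps}\|\varphi\|^{1-\eps}\qquad(k\ge0,\ 0<\eps<1).
\end{equation}

A neckpinch yields a profile as follows. For $|\sigma|\le2\tau$ one has
$\psi\le C\tau e^{-\tau/2}$, so \eqref{eq:cylindrical} applies. Every leaf survives
until $T$, hence $u\ge1-o(1)$ there and $u(0,\tau)\to1$. Let $\eta$ be an even
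cut-off function equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Replace $u$ by
$1+\eta(\sigma/\tau)(u-1)$. This changes $E$ only where $\tau\le|\sigma|\le2\tau$,
and by at most a power of $\tau$, hence by $O(e^{-\tau^2/10})$ in norm. We obtain a
profile of any rate $\gamma<\gamma_0$, and of every rate in the rotationally
symmetric case. From now on this cut-off is understood.

\subsection{The model profile}
Given a solution $a$ of \eqref{eq:a}, define
\[
G(u,\tau)=\tfrac14Y\bigl(\tau-\log(4\nu u^2),\,u^{-2}\bigr).
\]
The equation $\psi_s^2=\nu Y$ is then $u_\sigma^2=G(u,\tau)$. By Lemma \ref{lem:Y},
\[
G=\frac{1-u^{-2}}{4\tau}+O(\tau^{-2}\log\tau)\qquad(R^{-1/2}\le u\le\tau),
\]
and this may be differentiated in $u$. Differentiation in $\tau$ gains a factor
$1/\tau$ in the error. The value $p_2(1)=\frac12$ shows that $G$ has a simple zero
$u_0(\tau)=1-(1+o(1))/(4\tau)$, with $u_0'=(1+o(1))/(4\tau^2)$. Define the even
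function $U$ by
\[
U_{\sigma\sigma}=\tfrac12G_u(U,\tau),\qquad U(0,\tau)=u_0(\tau),\qquad U_\sigma(0,\tau)=0 .
\]
Then $U_\sigma^2=G(U,\tau)$. Translating $a$ by $c$ replaces $U$ by
$U(\cdot,\tau+c)$.

\begin{lemma}\label{lem:model}
$U$ is a profile of every rate $\gamma<1$. On each region $|\sigma|\le B\sqrt\tau$
one has $U=\sqrt{1+\sigma^2/(4\tau)}+o(1)$. In the norm $\|\cdot\|_1$,
\begin{equation}\label{eq:Uexp}
U=1+\frac{h_2+o(1)}{8\tau},\qquad U_\sigma=\frac{h_1+o(1)}{4\tau},\qquad
U_\tau=-\frac{h_2+o(1)}{8\tau^2}.
\end{equation}
\end{lemma}

\begin{proof}
For $|\sigma|\le2\tau$, the differential equation shows that
$U_\sigma=O(\tau^{-1/2})$, and that higher $\sigma$-derivatives are $O(1/\tau)$. In
the variable $\sigma/\sqrt\tau$ it converges to $U''=1/(4U^3)$, which gives the
second assertion. For $|\sigma|\le\tau^{1/4}$, one has
\[
U_{\sigma\sigma}=\frac{1+o(1)}{4\tau},\qquad
U_{\tau\sigma\sigma}=-\frac{1+o(1)}{4\tau^2}+O(\tau^{-1})U_\tau .
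\]
Integrating gives \eqref{eq:Uexp} there. For larger $|\sigma|$, Gronwall's
inequality bounds all terms by $Ce^{|\sigma|}$, so the Gaussian weight makes their
contribution negligible.

It remains to estimate the error $\cR=U_\tau-A(U-1)-\cN(U)$. Apply
$U_\sigma\pd_\sigma-U_{\sigma\sigma}$ to it. This operator takes $U_\tau$ to
$G_\tau/2$, a function $f(U)$ to $Gf_u-\frac12G_uf$, and a product $U_\sigma I$ to
$GI_\sigma$. Collecting terms, we find
\[
U_\sigma\cR_\sigma-U_{\sigma\sigma}\cR=\frac{\cE[Y]}{8U^2}.
\]
Write $U_\sigma=\sigma k(\sigma)$. Then $k$ is even and has bounded derivatives.
Also $k\ge c\tau^{-3/2}$, because $U_{\sigma\sigma}\ge c/\tau$ where $U\le2$, and
$|U_\sigma|\ge c\tau^{-1/2}$ elsewhere. With the even function
$h=\cE[Y]/(8U^2k^2)$, the identity reads $(\cR/U_\sigma)_\sigma=h/\sigma^2$. Since
$\cR/U_\sigma$ is odd,
\[
\cR=k\Bigl(-h(0)+\sigma\int_0^\sigma\frac{h(\sigma')-h(0)}{\sigma'^2}\,d\sigma'\Bigr).
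\]
Lemma \ref{lem:Y} now gives $\cR=O(e^{-\gamma\tau})$ for every $\gamma<1$.
\end{proof}

\subsection{The difference of two profiles}
Let $u$ and $\bar u$ be $\delta$-profiles of rate $\gamma>0$. Their difference
$\varphi=u-\bar u$ satisfies $\varphi_\tau=A\varphi+B\varphi+E$, where
$\|E\|\le Ce^{-\gamma\tau}$ and
\begin{align*}
Bf={}&\frac12\Bigl(\frac1{u\bar u}-1\Bigr)f
+(n-1)\Bigl(\frac{u_\sigma+\bar u_\sigma}uf_\sigma-\frac{\bar u_\sigma^2}{u\bar u}f\Bigr)\\
&-nf_\sigma\int_0^\sigma\frac{u_{\sigma\sigma}}u
-n\bar u_\sigma\int_0^\sigma\Bigl(\frac{f_{\sigma\sigma}}u
-\frac{\bar u_{\sigma\sigma}}{u\bar u}f\Bigr).
\end{align*}
The coefficients of $f$ and $f_\sigma$ are at most $C\delta(1+|\sigma|)$. So
\eqref{eq:Gauss} gives $\|Bf\|\le C\delta\|f\|_2$.

Let $\beta$ be different from all the numbers $m/2-1$. Split
$\varphi=\varphi_++\varphi_-$, where $\varphi_+$ contains the modes with
$m/2-1<\beta$. On these finitely many modes $A+\beta\ge c(2-A)$, and on the others
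$A+\beta\le-c(2-A)$. Taking the inner product of the equation with
$(2-A)\varphi_\pm$, we get
\begin{equation}\label{eq:energy}
\pm\frac d{d\tau}\bigl(e^{2\beta\tau}\|\varphi_\pm\|_1^2\bigr)\ge
e^{2\beta\tau}\bigl(c\|\varphi_\pm\|_2^2-C\delta\|\varphi\|_2^2-C\|E\|^2\bigr).
\end{equation}
For $\Lambda>0$, define
$F_{\beta,\Lambda}=e^{2\beta\tau}(\Lambda\|\varphi_+\|_1^2-\|\varphi_-\|_1^2)$. If
$\delta$ is small depending on $\beta$ and $\Lambda$, then
\begin{equation}\label{eq:F}
F_{\beta,\Lambda}'\ge e^{2\beta\tau}\bigl(c\|\varphi\|_2^2-C\|E\|^2\bigr).
\end{equation}

\subsection{Dichotomy for the difference}

\begin{lemma}\label{lem:dichotomy}
Let $u$ and $\bar u$ be profiles of rate $\gamma$. Either
$\|\varphi\|_1=O(e^{-\beta\tau})$ for all $\beta<\gamma$, or there is $m\ge2$ with
$m/2-1<\gamma$ such that
\[
\|\varphi-b(\tau)h_m\|_1=o(|b|),\qquad |b(\tau)|=e^{(1-m/2+o(1))\tau}.
\]
\end{lemma}

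In the second case we say that \emph{mode $m$ dominates}.

\begin{proof}
Call $\beta<\gamma$ \emph{fast} if
$\int^\infty e^{2\beta\tau}\|\varphi\|_2^2<\infty$. Negative $\beta$ are fast. If
$\beta$ is fast, then $e^{2\beta\tau}\|\varphi\|_1^2$ and its derivative are
integrable, so it tends to zero. Integrating \eqref{eq:F} to infinity gives
\[
\Lambda\|\varphi_+\|_1^2\le\|\varphi_-\|_1^2+C_\Lambda e^{-2\gamma\tau}
\]
for every $\Lambda$ and all large $\tau$. If $\beta$ is not fast, then \eqref{eq:F}
gives $F_{\beta,\Lambda}\to+\infty$ for every $\Lambda$. In that case
$e^{\beta\tau}\|\varphi\|_1\to\infty$ and $\|\varphi_-\|_1=o(\|\varphi_+\|_1)$.

Let $\beta_*\ge0$ be the supremum of the fast numbers, and suppose
$\beta_*<\gamma$. Then $\|\varphi\|_1=e^{-(\beta_*+o(1))\tau}$. Taking $\beta$
slightly below and slightly above $\beta_*$, we see that the modes with
$m/2-1\ne\beta_*$ add up to $o(\|\varphi\|_1)$. So $\beta_*=m/2-1$ for some $m$,
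and that mode dominates.
\end{proof}

Taking $\bar u=1$, we see that a neckpinch is nondegenerate exactly when mode $2$
dominates $u-1$. We use the same word for profiles. By \eqref{eq:Uexp}, $U$ is
nondegenerate.

\subsection{The neutral mode}
For a profile $u$, write $u=1+b_uh_2+u^\perp$ with $u^\perp\perp h_2$.

\begin{lemma}\label{lem:neutral}
If $u$ is nondegenerate, then $b_u=(1+o(1))/(8\tau)$. If $u$ and $\bar u$ are both
nondegenerate, then $1/b_{\bar u}-1/b_u$ has a finite limit, which is nonzero if
mode $2$ dominates $u-\bar u$.
\end{lemma}

\begin{proof}
Let $u,\bar u$ be any two profiles for which mode $2$ dominates $\varphi$. Write
$\varphi=b(h_2+\zeta)$ with $b=b_u-b_{\bar u}$, so that $\zeta\perp h_2$ and
$\|\zeta\|_1\to0$. Put $\varrho=(\|u-1\|+\|\bar u-1\|)^{3/4}$. By \eqref{eq:Gauss}
and \eqref{eq:interp}, every derivative of $u-1$ and $\bar u-1$, multiplied by any
polynomial, has norm $O(\varrho)$. The formula for $B$ therefore gives
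\[
\|Bh_2\|\le C\varrho,\qquad |(h_2,Bf)|\le C\varrho\|f\|_2 .
\]
If $u-1$ and $\bar u-1$ are replaced by $b_uh_2$ and $b_{\bar u}h_2$, the part of
$Bh_2$ that is linear in them equals $-(b_u+b_{\bar u})$ times
\[
\tfrac12h_2^2+h_2'^2=\tfrac12h_4+8h_2+12 .
\]
Consequently,
\[
\frac{(h_2,Bh_2)}{\|h_2\|^2}=-8(b_u+b_{\bar u})
+O\bigl(\|u^\perp\|_2+\|\bar u^\perp\|_2+\varrho^2\bigr).
\]
Since $|b|=e^{o(\tau)}$ and $\varrho\ge c|b|^{3/4}$, we have $\|E/b\|\le\varrho^2$
for large $\tau$. Projecting the equation for $\varphi$ onto $h_2$ thus yields
$|b'/b|\le C\varrho(1+\|\zeta\|_2)$, and more precisely
\begin{equation}\label{eq:b}
\frac{b'}b=-8(b_u+b_{\bar u})
+O\bigl(\|u^\perp\|_2+\|\bar u^\perp\|_2+\varrho^2+\|\zeta\|_2^2\bigr).
\end{equation}
With $P$ the projection onto $h_2^\perp$, one also has
\[
\zeta_\tau-A\zeta=P(B\zeta+Bh_2+E/b)-(b'/b)\zeta .
\]
The right side has norm at most $o(1)\|\zeta\|_2+C\varrho$. Because $\zeta$ has no
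neutral component, the derivation of \eqref{eq:F} applies to it with $\beta=0$.
Since $\|\zeta\|_1$ is bounded, integration gives
\begin{equation}\label{eq:zeta}
\int_{\tau_0}^\tau\|\zeta\|_2^2\le C+C\int_{\tau_0}^\tau\varrho^2 .
\end{equation}

First take $\bar u=1$. Then $b=b_u\to0$ has a fixed sign,
$\varrho^2\le C|b|^{3/2}$, and $\|u^\perp\|_2\le b^2+\|\zeta\|_2^2$. With
$I=\int_{\tau_0}^\tau b$, estimates \eqref{eq:b} and \eqref{eq:zeta} give
\[
\log|b|=-8I+O\Bigl(1+\int_{\tau_0}^\tau|b|^{3/2}\Bigr).
\]
The left side tends to $-\infty$. So $b>0$, $I\to\infty$, and
$I'=e^{-(8+o(1))I}$. It follows that $I=(\frac18+o(1))\log\tau$ and
$b=\tau^{-1+o(1)}$. Hence $\varrho^2$, $\|\zeta\|_2^2$ and $\|u^\perp\|_2$ are
integrable, and $\log b_u+8\int b_u$ converges. This says that $(e^{8I})'$ has a
positive limit, so $b_u\sim1/(8\tau)$.

Now let $u$ and $\bar u$ be nondegenerate. If mode $2$ dominates $\varphi$, the
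error in \eqref{eq:b} is integrable by what was just proved and \eqref{eq:zeta}. So
$\log|b|-\log b_u-\log b_{\bar u}$ converges, and
$1/b_{\bar u}-1/b_u=b/(b_ub_{\bar u})$ has a nonzero limit. Otherwise $b$ decays
exponentially, and the limit is zero.
\end{proof}

\subsection{Convergence in the core}
We now prove Theorem \ref{Main}. Let $\gamma_*=\min\{\gamma_0,\frac12\}$ in general,
$\gamma_*=\frac12$ under rotational symmetry, and $\gamma_*=1$ under both
symmetries. Fix $0<\gamma<\gamma_*$; we prove the theorem with $\kappa=2\gamma$.

By \eqref{eq:Uexp}, $1/b_U(\tau+c)-1/b_U(\tau)\to8c$. So by Lemma
\ref{lem:neutral} we can choose $a$ such that $1/b_U-1/b_u\to0$. Then mode $2$ does
not dominate $\varphi=u-U$. In the even case, mode $3$ cannot dominate either. By
Lemma \ref{lem:dichotomy} and \eqref{eq:interp},
\begin{equation}\label{eq:close}
\|u-U\|_k=O(e^{-\beta\tau})\qquad\text{for all }k\text{ and all }\beta<\gamma_* .
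\end{equation}
Fix $\beta\in(\gamma,\gamma_*)$, and then $\eps\in(0,1)$ with
$\beta+\eps^2<\gamma_*$. On the \emph{core} $|\sigma|\le\eps\sqrt\tau$,
\eqref{eq:Gauss} gives $|\varphi|+|\varphi_\sigma|\le Ce^{-\beta\tau}$. Therefore
\begin{equation}\label{eq:core}
\psi_s^2-\nu Y=4\nu\bigl(u_\sigma^2-G(u,\tau)\bigr)=O(\psi^{2\beta})
\qquad\text{in the core.}
\end{equation}

\subsection{Convergence in the outer region}
We treat $s>0$; the other side is the same. Let $t_1$ be close to $T$, and let $x_1$
be the leaf with $\sigma=\eps\sqrt\tau$ at time $t_1$. Consider
\[
\Omega=\{(x,t):\ t_1\le t<T,\ x\le x_1,\ \sigma\ge\eps\sqrt\tau\}.
\]
Below, $o(1)$ is small uniformly on $\Omega$ when $t_1$ is close to $T$. Let
\[
\xi=\psi^2-4\nu(T-t)=(1-w)\psi^2 .
\]
If $(x,t)\in\Omega$, the leaf $x$ had $\sigma=\eps\sqrt\tau$ at some time
$t_*\in[t_1,t]$. At that time $u^2=1+\eps^2/4+o(1)$. Afterwards, by
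\eqref{eq:cylindrical}, $\psi$ decreases and $\xi$ changes by $o(T-t_*)$. Hence
\begin{equation}\label{eq:xi}
\xi\ge c(T-t_*)\quad\text{and}\quad 1-w\ge\eps^2/10\qquad\text{on }\Omega .
\end{equation}
So $Z(r,t)=\sqrt{\nu Y}$ is smooth for the relevant values of $(r,t)$. It is
comparable to $\ell^{-1/2}$, and $rZ_r$ and $r^2Z_{rr}$ are $O(\ell^{-1/2})$.

Put $\omega=\psi_s-Z(\psi,t)$. From \eqref{eq:approx} one computes
\[
\omega_t-\omega_{ss}-(n-2)\frac{\psi_s}\psi\omega_s=\Phi(\psi_s)+O(\psi^{2\gamma-2}),
\]
where, with $r=\psi$,
\[
\Phi(q)=q^2Z_{rr}+(n-2)\frac{q^2Z_r}r
+(n-1)(1-q^2)\Bigl(\frac q{r^2}+\frac{Z_r}r\Bigr)-Z_t .
\]
Now $\Phi(Z)=-\cF[Z^2]/(2Z)=O(\psi^{2\gamma-2})$ by Lemma \ref{lem:Y}. Also
$\Phi(\psi_s)-\Phi(Z)=c_0\omega$, with $c_0=(n-1+o(1))\psi^{-2}$. Thus
$|\mathcal P\omega|\le C\psi^{2\gamma-2}$, where
\[
\mathcal P=\pd_t-\pd_s^2-(n-2)\frac{\psi_s}\psi\pd_s-c_0 .
\]

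As a barrier we use $W=\xi^{1+\gamma}/\psi^2$, which is comparable to
$\psi^{2\gamma}$ by \eqref{eq:xi}. By \eqref{eq:cylindrical}, the quantities
$\xi_t$, $\xi_s/\psi$ and $\xi_{ss}$ are $o(1)$, while
$(\psi^{-2})_t=(2(n-1)+o(1))\psi^{-4}$. Hence
\[
\mathcal PW=(n-1+o(1))\frac W{\psi^2}\ge c\psi^{2\gamma-2}.
\]
The parabolic boundary of $\Omega$ lies on $\sigma=\eps\sqrt\tau$ and $x=x_1$. On
the first part, $\psi_s>0$, and \eqref{eq:core} gives $|\omega|\le CW$. On the
second, $\omega$ is bounded, and $W$ is bounded below by \eqref{eq:xi}. The maximum
principle, applied to $\omega/W$, gives $|\omega|\le CW$ on $\Omega$. Together with
\eqref{eq:core} and Lemma \ref{lem:Y}, this proves \eqref{eq:main}.

Along a leaf $x\ne x_0$ in the core, $(\log|\sigma|)_\tau=\frac12+o(1)$. So the leaf
leaves the core, and by \eqref{eq:xi} it does not pinch. Outside the core,
$|\psi_s|\ge c\ell^{-1/2}$ once $\psi$ is small, so the length
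$\int d\psi/|\psi_s|$ is bounded. The statement about curvature is part of Lemma
\ref{lem:reduction}. Finally, translating $a$ by $c\ne0$ changes $Y$ by
$-(c+o(1))(1-w)\ell^{-2}$ on $\Omega$, which proves that $a$ is unique. This
completes the proof of Theorem \ref{Main}.\qed

\section{Stability and sharpness}\label{sec:stability}

\subsection{Initial data}
Let $g$ be as in Theorem \ref{Open}. By \eqref{eq:AK}, the Type I bound, Shi's
estimates and interpolation, the points with $|\sigma|\le\sqrt\tau$ are centers of
$o(1)$-necks as $t\nearrow T$. Those with $|\sigma|=\sqrt\tau$ have $u^2\to5/4$, so
Lemma \ref{lem:forward} controls them until time $T$. Hence $g$ satisfies (NP). Its
neckpinch is nondegenerate by \eqref{eq:AK}. Let $u_*$ be its profile and $U$ the
associated model, so that \eqref{eq:close} holds with $\gamma_*=1$.

We choose constants in the following order. Let
$\beta=\frac12\min\{\gamma_0,\frac12\}$ and $\eps=\sqrt\beta$. Take
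$\delta\ll\min\{\eps^2,\delta_0\}$ small enough for the uses of \eqref{eq:energy}
and \eqref{eq:F} below. Take $\delta'\ll\delta$ as in Lemma \ref{lem:forward}, for
the parameters $\delta/2$ and $\eps^2/10$. Let $\cU$ be a neighborhood of the
singular orbit so small that, for $t$ near $T$, all its points are centers of
$\delta'/2$-necks of $g$, and $\psi$ increases with $|s|$ outside the core. Finally,
let $\tau_0=-\log(T-t_0)$ be large. In this section, $o(1)$ refers to
$\tau_0\to\infty$.

Put $\hat h_j=h_j/\|h_j\|_1$. For $\alpha=(\alpha_0,\alpha_1,\alpha_2)$ with
$|\alpha|\le2$, we specify a flow $\tilde g$, a trial singular time $\tilde T$, a
base leaf, and a reference profile $\bar u$. The variables \eqref{eq:variables} are
formed from these, and $\varphi=u-\bar u$.

\medskip
\noindent\textbf{Family A. }Let $\tilde g$ be any Ricci flow that is very close to
$g$ on $[0,t_0]$; how close is decided after $t_0$ is chosen. Let
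$\tilde T=T+\vartheta_0(T-t_0)$. At time $t_0$, move the base leaf from the center of
the neck by $\vartheta_1\sqrt{T-t_0}$. Take $\bar u=U(\cdot,\tau+\vartheta_2)$. If
$\vartheta_j=O(\tau_0^2e^{-\beta\tau_0})$, then the profile at $t_0$ is as close as
we wish to
\[
(1+\vartheta_0)^{-1/2}\,u_*\bigl(\vartheta_1+\sigma\sqrt{1+\vartheta_0},\,\tau_0\bigr).
\]
By \eqref{eq:Uexp} and \eqref{eq:close}, at that time
\[
\varphi=-\vartheta_0\frac{h_0+o(1)}2+\vartheta_1\frac{h_1+o(1)}{4\tau_0}
+\vartheta_2\frac{h_2+o(1)}{8\tau_0^2}+o(e^{-\beta\tau_0})
\]
in $\|\cdot\|_1$. We take each $\vartheta_j$ proportional to $\alpha_j$, so that
\begin{equation}\label{eq:initial}
e^{\beta\tau_0}\varphi\big|_{t_0}=\sum_{j=0}^2\alpha_j\hat h_j+f+o(1)
\end{equation}
holds with $f=0$.

\medskip
\noindent\textbf{Family B. }Let $m\in\{3,4\}$ and $f=\frac12\hat h_m$. Start
$\tilde g$ at time $t_0$ from the warped product obtained from $g(t_0)$ by adding
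\[
e^{-\beta\tau_0}\,\eta(\sigma/\tau_0)\Bigl(\sum_{j=0}^2\alpha_j\hat h_j+f\Bigr)
\]
to its rescaled radius. Keep the time $T$ and the base leaf, and take $\bar u=u_*$.
If $m=4$, set $\alpha_1=0$, so that everything is even. Again \eqref{eq:initial}
holds.

\subsection{Persistence of the neck}

\begin{lemma}\label{lem:persist}
Let $\tau_0$ be large. For as long as $t<\tilde T$ and
$\|\varphi\|_1\le2e^{-\beta\tau}$, the flow $\tilde g$ continues to exist, and $u$ is
a $C\delta$-profile of a rate larger than $\beta$, with constants independent of
$\tau_0$. If the bound holds for all $t<\tilde T$, then the base leaf is a
nondegenerate neckpinch with the properties in Theorem \ref{Open}(1).
\end{lemma}

\begin{proof}
Pseudolocality, applied from time $t_0$, bounds the curvature of $\tilde g$ outside
$\cU$ and near $\pd\cU$ for $t_0\le t<\tilde T$, independently of $t_0$. Suppose that
from $t_0$ up to some time, every point of $\cU$ is the center of a $\delta$-neck and
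has $u\ge\frac12$. We shall improve this to $\delta/2$ and $\frac34$. The first
assertion then follows by continuity.

For Family A, Lemma \ref{lem:reduction} applies with $K$ independent of $t_0$,
because $\tilde g$ is close to $g$ on $[0,t_0]$. For Family B, the equations
\eqref{eq:flow} hold exactly. The derivative bounds then follow from Shi's estimates
and the corresponding bounds at $t_0$. In both cases $u$ is a $C\delta$-profile as
claimed.

On $|\sigma|\le2\eps\sqrt\tau$, \eqref{eq:Gauss} gives
$|\varphi|\le Ce^{-\beta\tau/2}$. By interpolation, $u-\sqrt{1+\sigma^2/(4\tau)}$ is
$o(1)$ there, together with its derivatives. So the rescaled curvature tensor is
close to that of a cylinder, and each point of the core is the center of a
$\delta'$-neck with $u\ge\frac34$.

Follow any other point of $\cU$ backward in time until it meets the core or reaches
$t_0$, say at time $t_*$. At that time it is the center of a $\delta'$-neck whose
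radius satisfies
\[
r^2\ge(1+\eps^2/5)\,4\nu(\tilde T-t_*).
\]
On the boundary of the core this was just shown, and at $t_0$ it follows from the
choice of $\cU$. By Lemma \ref{lem:forward}, the point remains the center of a
$\delta/2$-neck, and has $1-w\ge\eps^2/20$. In particular $u\ge1$. This is the
required improvement.

Now suppose that the bound on $\varphi$ holds for all $t<\tilde T$. The necks in the
core become arbitrarily fine as $t\nearrow\tilde T$. By Lemma \ref{lem:forward}, so
do the necks at points whose time $t_*$ tends to $\tilde T$. Where $t_*$ stays away
from $\tilde T$, the curvature is bounded. This proves (NP). The base leaf pinches,
and it is nondegenerate because $\varphi$ decays exponentially.

Any interval of leaves around the base leaf contains the core at some time $t_2$. On
the leaves outside it, $\xi\ge c\eps^2(\tilde T-t_2)$ at that time, and $\xi$ later
changes by at most $C\delta(\tilde T-t_2)$. So the curvature is bounded outside the
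interval. Together with Theorem \ref{Main}, this bounds the diameter.
\end{proof}

\subsection{Choice of the parameters}

\begin{lemma}\label{lem:shoot}
In each family there is $\alpha$ for which $\|\varphi\|_1\le2e^{-\beta\tau}$ for all
$t\in[t_0,\tilde T)$.
\end{lemma}

\begin{proof}
Let $F=F_{\beta,1}$ and $q=e^{2\beta\tau}\|\varphi_-\|_1^2$. Initially
$q\le\frac14+o(1)$. While $F\le1$ and Lemma \ref{lem:persist} applies,
\eqref{eq:energy} gives
\[
q'\le-cq+C\delta+o(1).
\]
So $q\le1$ and $e^{2\beta\tau}\|\varphi\|_1^2=F+2q\le3$. Thus the required bound
cannot fail before $F$ exceeds $1$. Moreover, \eqref{eq:F} gives $F'>0$ at the first
time at which $F=1$.

Suppose that for every $\alpha$ there is a first time at which $F\ge1$. By this
transversality, it depends continuously on $\alpha$. By \eqref{eq:initial}, it equals
$t_0$ when $|\alpha|=2$. Evaluating $\varphi_+/\|\varphi_+\|_1$ at that time gives a
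continuous map from the parameter ball to the unit sphere of the span of
$h_0,h_1,h_2$ (of $h_0,h_2$ in the even case). By \eqref{eq:initial}, its restriction
to the boundary has degree one. This is impossible.
\end{proof}

Applied to Family A, Lemmas \ref{lem:persist} and \ref{lem:shoot} prove Theorem
\ref{Open}(1). Indeed, $\tilde g$ is as close to $g$ on $[0,t_0]$ as we wish if
$\tilde g(0)$ is close enough to $g(0)$.

\subsection{The optimal exponents}
Take the solution that Lemma \ref{lem:shoot} selects from Family B. It has the same
$T$ as $g$. It also has the same $a$, because $\varphi$ decays exponentially.

Both flows are exact warped products, so $\|E\|\le Ce^{-\tau^2/10}$. Let
$\beta'=m/2-3/4$. For the splitting at $\beta'$, the mode $h_m$ belongs to
$\varphi_+$. So \eqref{eq:initial} gives $F_{\beta',1}(\tau_0)\ge1$ when $\tau_0$ is
large. By \eqref{eq:F}, $F_{\beta',1}\ge\frac12$ for all later times. Thus
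\[
\tfrac12e^{-\beta'\tau}\le\|\varphi\|_1\le2e^{-\beta\tau}.
\]
By Lemma \ref{lem:dichotomy}, and by parity when $m=4$, mode $m$ dominates. That is,
$\varphi=b(h_m+o(1))$ with $|b|=e^{(1-m/2+o(1))\tau}$, where $o(1)$ now refers to
$\tau\to\infty$.

On $1\le\sigma\le4$ one has $\bar u_\sigma\sim\sigma/(4\tau)$ and
$\bar u_{\sigma\sigma}\sim1/(4\tau)$. So we may write
$\bar u_\sigma^2=\bar G(\bar u,\tau)$ there, with $\bar G_u=2\bar u_{\sigma\sigma}$
and $\bar G_{uu}=O(\tau)$. In $L^2(2,3)$, Taylor's formula gives
\[
u_\sigma^2-\bar G(u,\tau)
=2\bar u_\sigma\varphi_\sigma-2\bar u_{\sigma\sigma}\varphi
+O(\tau\varphi^2+\varphi_\sigma^2)
=\frac b{2\tau}\bigl(\sigma h_m'-h_m+o(1)\bigr).
\]
The polynomial $\sigma h_m'-h_m$ is not zero. Multiplied by $4\nu$, the left side is
the difference between the two values of $\psi_s^2$ at equal radius and time. Since
$\psi^2$ is comparable to $e^{-\tau}$ in this region, that difference has size
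$\psi^{m-2+o(1)}$. This proves Theorem \ref{Open}(2).\qed

\end{document}
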